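\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ple}{\preccurlyeq}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Frob}{Frob}

\newtheorem{theorem}{Theorem}[section]
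\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A polynomial open image theorem\\ for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How large can the index in the open image theorem for an abelian variety $A$ over a number field $K$ be? We show that the index of the $\ell$-adic Galois image in the integral points of its Zariski closure, for every prime $\ell$, and the adelic index of its semisimple part are polynomially bounded in $[K:\Q]$, the Faltings height of $A$ and the norms of two auxiliary primes. There is no restriction on $A$, and the Mumford--Tate conjecture is not assumed.

One step of the proof resembles the approximation principle of Finis and Lapid, but the ambient group and its integral structure are allowed to vary.

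As an application we bound the index in Serre's open image theorem for $\GSp_{2g}(\hat\Z)$ in terms of $g$, $[K:\Q]$ and the height alone. This bound is exponential in the height, and polynomial under the generalized Riemann hypothesis.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$ of degree $d$. We are concerned with the image $H$ of the absolute Galois group of $K$ acting on the torsion points of $A$, and with its $\ell$-adic projections $H_\ell$. Serre proved that $H$ has finite index in $\GSp_{2g}(\hat\Z)$ if $A$ is principally polarized, $\End(A_{\bar K})=\Z$, and $g$ is odd or equal to $2$ or $6$ \cite{SerreIV}. For arbitrary $A$, the group $H_\ell$ is open in its Zariski closure \cite{Bog}, and by the work of Serre and Wintenberger \cite{SerreIV,Win} the semisimple part of $H$ is adelically open (cf.\ also \cite{CM}). The proofs do not bound the indices. Our topic is the problem of bounding them in terms of $A$.

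Write $h$ for the maximum of $1$ and the stable Faltings height of $A$. For elliptic curves, Masser and W\"ustholz bounded the exceptional primes by a power of $dh$ \cite{MW1}, and Lombardo did the same for the adelic index \cite{Lom1} (see \cite{Fur} for sharper bounds over $\Q$). Lombardo also treated products of elliptic curves \cite{Lom2} and the CM case \cite{Lom4}, and bounded the exceptional primes for abelian surfaces and $\GL_2$-varieties \cite{Lom3}. The closest earlier result for general $A$ is due to Zywina \cite{Zyw}. He shows that $H_\ell$ is as large as possible, up to bounded index, once $\ell$ exceeds a fixed power of $dh\,\mathrm{N}\fq$. Here $\fq$ is an auxiliary prime whose Frobenius torus has maximal rank. This leaves open the size of $H_\ell$ at the smaller primes. Moreover, their product may be exponentially large, so that bounds at each prime separately would not give a polynomial adelic bound. As far as we know, no bound for the adelic index in terms of the height was available even for abelian surfaces with $\End(A_{\bar K})=\Z$.

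Our main result (Theorem \ref{thm:main}) covers all abelian varieties and all primes. It bounds the $\ell$-adic index for every $\ell$, as well as the adelic index of the semisimple part, by $c(dhQ)^\gamma$. The constants $c$ and $\gamma$ depend only on $g$, and $Q$ is a bound for the norms of two auxiliary primes. In \S\ref{sec:height} we eliminate $Q$. A special case of the outcome (Theorem \ref{thm:height}) is the following. If $A$ is principally polarized with $\ell$-adic monodromy group $\GSp_{2g}$, then
\[
[\GSp_{2g}(\hat\Z):H]\le
\begin{cases}
e^{c(g,d)\,h}&\text{unconditionally,}\\
c(g,d)\,h^{\gamma(g)}&\text{under GRH.}
\end{cases}
\]

One step of our proof resembles the approximation principle of Finis and Lapid \cite{FL}. In a fixed semisimple group, a subgroup of level $\ell^m$ is, up to bounded index, congruent modulo $\ell^{\lceil\varepsilon m\rceil}$ to a subgroup of a proper algebraic subgroup, with $\varepsilon>0$ independent of $\ell$. A polynomial bound for the level should therefore follow if such congruences can be excluded at polynomial cost. Their theorem does not apply directly, because the monodromy groups vary with $A$ and $\ell$ and have no given model over $\Z$. In \S\ref{sec:approx} we prove a version for Lie lattices normalized by a generic element, with constants that depend only on the size of the matrices (Theorem \ref{thm:approx}). The approximating subgroup then has maximal rank, and a congruence with it forces the discriminant of an associated order to be large.

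In \S\ref{sec:open} we bound this discriminant by the isogeny estimates of Masser--W\"ustholz and Gaudron--R\'emond. To pass between groups and Lie lattices without any loss at large primes, we use Nori's theorem \cite{Nori} and its extension to $\Z_\ell$ in \cite[\S4]{FL}. The idea of recognizing the image modulo a large prime from its rank and its commutant is Serre's \cite{SerreIV}, and it also underlies \cite{Win,Zyw}. Lie lattices were used at small primes in \cite{Lom1,Lom2} for products of copies of $\SL_2$.

We do not compute the constants, and we do not know how to obtain a polynomial bound in $h$ alone without GRH. Bounds independent of $h$ are a much harder matter, already for rational torsion points. For recent progress on the latter see \cite{LY,GG}.

\section{The approximation theorem for Lie lattices}\label{sec:approx}

\subsection{The general setup}
Fix $n\ge1$ and a prime $\ell$, and let $v$ be the valuation of $\bar\Q_\ell$ with $v(\ell)=1$. Let $T=\Z_\ell^n$ and $V=T\otimes\Q_\ell$, and let $G\subset\GL(V)$ be a connected reductive group over $\Q_\ell$. Nothing is assumed about the position of $G$ relative to $T$. Write $\fg=\Lie G$ and $\fg'=[\fg,\fg]$. Let $B\subset\End V$ be the span of $G(\Q_\ell)$, a semisimple algebra containing $\fg$. We set
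\[
L_0=\fg'\cap\End T,\qquad Z=(\text{center of }B)\cap\End T .
\]
The form $\tr(xy)$ is non-degenerate on $B$ and on $\fg'$. For a lattice $M$ in either space let $\delta(M)$ be the valuation of its Gram determinant. Then $\delta(M)\ge0$ if $M\subset\End T$, and
\begin{equation}\label{eq:disc}
\delta(M)=\delta(M_1)+2v([M_1:M])\quad\text{for }M\subset M_1 .
\end{equation}

\begin{definition}
A \emph{Lie lattice} is a $\Z_\ell$-Lie subalgebra $L$ of $\fg\cap\End T$ such that $L'=L\cap\fg'$ spans $\fg'$. Its \emph{level} is the least power $\ell^m$, $m\ge0$, with $\ell^mL_0\subset[L',L']$.
\end{definition}

\begin{definition}
An element $F\in G(\Q_\ell)\cap\GL(T)$ is \emph{generic} if it generates a Zariski dense subgroup of a maximal torus $\bT$ of $G$. If $\lambda_1,\dots,\lambda_n$ are its eigenvalues, we let $D(F)\in\Z_\ell$ be the product of the non-zero numbers $\lambda_i\lambda_j-\lambda_k\lambda_l$, taken over all quadruples $(i,j,k,l)$.
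\end{definition}

\begin{theorem}\label{thm:approx}
There are $\varepsilon>0$ and an integer $c_0\ge1$, depending only on $n$, for which the following holds. Let $L$ be a Lie lattice of level $\ell^m$ normalized by a generic element $F$, and assume that $\varepsilon m>v(c_0)$. Then there are a finite extension $E$ of $\Q_\ell$ with ring of integers $\cO$, a connected reductive subgroup $X$ of $G_E$ containing $\bT$, a $Z$-stable $\cO$-lattice $U\subset V\otimes E$ and an element $\varpi\in\cO$ with $v(\varpi)\ge\varepsilon m-v(c_0)$, such that
\begin{equation}\label{eq:approx}
c_0D(F)\,L\subset(\Lie X\cap\End U)+\varpi\End U .
\end{equation}
Moreover, the algebra $B_X$ generated by $\Lie X$ and $Z$ is a proper subalgebra of $B\otimes E$.
\end{theorem}

\begin{remark}
The form of this statement follows \cite[Theorem 2.12]{FL}. There the ambient Lie algebra is fixed, and the approximating subalgebra is obtained from the elementary divisors of $L$ by Greenberg's lifting theorem. Here the elementary divisors are indexed by the roots of $\bT$, and the subalgebra can be written down. The uniformity in $G$ is paid for by the change of lattice from $T$ to $U$.
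\end{remark}

We first derive the consequence that will be used later.

\begin{corollary}\label{cor:disc}
Let $L$ be a Lie lattice of level $\ell^m$ normalized by a generic element $F$. If the $\Z_\ell$-algebra generated by $L$ and $Z$ contains an order $R$ of $B$, then
\[
m\le C\bigl(\delta(R)+v(c_0D(F))\bigr),
\]
where $C$ depends only on $n$.
\end{corollary}

\begin{proof}
We may assume that $\varepsilon m>v(c_0)$. By \eqref{eq:disc} we may also assume that $R$ is equal to the algebra generated by $L$ and $Z$. As $\dim R/\ell R\le n^2$, Nakayama's lemma shows that $R$ is spanned by products $zy_1\cdots y_k$ with $z\in Z$, $y_i\in L$ and $k\le n^2$. Put $a=(c_0D(F))^{n^2}$. By \eqref{eq:approx}, every element of $aR$ is congruent modulo $\varpi\End U$ to an element of $B_X\cap\End U$. Since $\dim B_X<\dim B$, the Gram matrix of $aR$ is congruent modulo $\varpi$ to a singular matrix over $\cO$. Hence
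\[
\varepsilon m-v(c_0)\le v(\varpi)\le\delta(aR)\le\delta(R)+2n^4v(c_0D(F)).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}
The constants $C_1,C_2,C_3\ge1$ below depend only on $n$. Let $E$ split $\bT$. Write $\ft=\Lie\bT_E$, let $\Phi$ be the root system, and choose a Chevalley basis $x_\alpha$, $h_\alpha$ of $\fg'\otimes E$. Up to conjugacy, only finitely many semisimple Lie algebras act faithfully on an $n$-dimensional space over $\bar\Q$. We can therefore choose $c_0$, depending only on $n$, which is divisible by $6$, by the positive integers $\tr(x_\alpha x_{-\alpha})=\frac12\tr h_\alpha^2$, and by the Gram determinant of the simple coroots. Put $\kappa=v(c_0)$.

\smallskip
\emph{The elementary divisors.} Write $L_\cO=L\otimes\cO$ and
\[
M=(L_\cO\cap\ft)\oplus\bigoplus_{\alpha\in\Phi}(L_\cO\cap Ex_\alpha).
\]
This is a Lie subalgebra of $L_\cO$. Distinct weights of $\bT$ on $\End V$ take distinct values at $F$, and these values are of the form $\lambda_i/\lambda_k$. By Lagrange interpolation, $D(F)$ times the projection to a weight space is a polynomial in $\Ad F$ with coefficients in $\cO$. Thus
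\begin{equation}\label{eq:DL}
D(F)L_\cO\subset M .
\end{equation}
Write $L_\cO\cap Ex_\alpha=\cO y_\alpha$ with $y_\alpha=a_\alpha x_\alpha\ne0$, and set
\[
f(\alpha)=v(a_\alpha)+\kappa,\qquad f(0)=0,\qquad w(\alpha)=f(\alpha)+f(-\alpha).
\]
We have $f(\alpha+\beta)\le f(\alpha)+f(\beta)$ whenever $\alpha$, $\beta$ and $\alpha+\beta$ lie in $\Phi\cup\{0\}$. Indeed, if all three are roots, this follows from $[y_\alpha,y_\beta]\in M$, because the structure constants divide $6$. If $\beta=-\alpha\ne0$, it follows from $\tr(y_\alpha y_{-\alpha})\in\cO$. More generally,
\begin{equation}\label{eq:subadd}
f(\gamma)\le f(\beta_1)+\dots+f(\beta_k)\quad\text{if }\gamma=\beta_1+\dots+\beta_k\in\Phi\cup\{0\},\ \beta_i\in\Phi .
\end{equation}
This follows by induction on $k$ once we find $i$ with $\gamma-\beta_i\in\Phi\cup\{0\}$. If $\gamma=0$ any $i$ will do. Otherwise take $i$ such that the scalar product of $\gamma$ and $\beta_i$ is positive.

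Let $\mu=\max_\alpha w(\alpha)\ge0$. (The set $\Phi$ is non-empty, since $m>0$.) Put $b_\alpha=a_\alpha a_{-\alpha}$, so that $v(b_\alpha)\le\mu$. The module $[L',L']\otimes\cO$ contains the elements
\[
[y_\alpha,y_{-\alpha}]=b_\alpha h_\alpha\quad(\alpha\text{ simple}),\qquad[b_\alpha h_\alpha,y_\alpha]=2b_\alpha y_\alpha\quad(\alpha\in\Phi).
\]
They form a basis of $\fg'\otimes E$, whose Gram determinant has valuation at most $C_1(\mu+\kappa)$ by the choice of $c_0$. Since $\delta(L_0)\ge0$, we infer from \eqref{eq:disc} that
\begin{equation}\label{eq:mmu}
m\le v([L_0:[L',L']])\le C_1(\mu+\kappa).
\end{equation}

\smallskip
\emph{The subgroup.} Choose $C_2$ such that, for every symmetric subset $\Psi_0\subset\Phi$, each root in $\Z\Psi_0$ is a sum of at most $C_2$ elements of $\Psi_0$. Choose $C_3$ such that the cone of relations $\sum_\alpha k_\alpha\alpha=0$ with real $k_\alpha\ge0$ is generated by integral relations with $\sum k_\alpha\le C_3$. We take $C_1,C_2,C_3$ to be integers and set
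\[
\varepsilon=(C_1C_2C_3)^{-1},\qquad\eta=\mu/(C_2C_3).
\]
By \eqref{eq:mmu} we have $\eta\ge\varepsilon m-\kappa>0$. Let
\[
\Psi_0=\{\alpha\in\Phi:w(\alpha)<\mu/C_2\},\qquad\Psi=\Phi\cap\Z\Psi_0 .
\]
By \eqref{eq:subadd} we have $w(\alpha)<\mu$ on $\Psi$, so that $\Psi\ne\Phi$. The set $\Psi$ is closed and symmetric, and therefore it is the root system of a connected reductive subgroup $X\supset\bT$. The weights of $\bT$ on $B_X$ lie in $\Z\Psi_0$. Hence $B_X$ does not contain $x_\alpha$ for $\alpha\notin\Psi$, which gives the last assertion of the theorem.

\smallskip
\emph{The lattice.} Put $f_1(\alpha)=f(\alpha)$ for $\alpha\in\Psi$ and $f_1(\alpha)=f(\alpha)-\eta$ for $\alpha\in\Phi\setminus\Psi$. We claim that there is a linear form $\xi:\Q\Phi\to\Q$ with $\xi(\alpha)\le f_1(\alpha)$ for all $\alpha\in\Phi$. By Farkas' lemma it suffices to check that $\sum k_\alpha f_1(\alpha)\ge0$ for each integral relation with $k_\alpha\ge0$ and $\sum k_\alpha\le C_3$. If the relation involves only roots in $\Psi$, this is \eqref{eq:subadd} for $\gamma=0$. If it involves a root $\beta\notin\Psi$, then \eqref{eq:subadd} for $\gamma=-\beta$ gives
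\[
\sum k_\alpha f(\alpha)\ge w(\beta)\ge\mu/C_2=C_3\eta,
\]
and the claim follows.

After enlarging $E$ we can choose $\varpi$ with $v(\varpi)=\eta$ and a homomorphism $t:\Z\Phi\to E^\times$ with $v\circ t=\xi$. The elements $x'_\alpha=t(\alpha)x_\alpha$ and $h_\alpha$ again form a Chevalley basis, and
\begin{equation}\label{eq:rescaled}
c_0y_\alpha\in\cO x'_\alpha\quad(\alpha\in\Psi),\qquad c_0y_\alpha\in\varpi\cO x'_\alpha\quad(\alpha\notin\Psi).
\end{equation}
Decompose $V\otimes E$ into irreducible representations of $G_E$. Each of them contains an $\cO$-lattice which is stable under the $x'_\alpha$ and is the sum of its weight components \cite[\S2]{Ste}. Let $U$ be the sum of these lattices. The elements of $Z$ and of $L_\cO\cap\ft$ act by scalars on the weight spaces of each summand. These scalars are integral, being eigenvalues of integral matrices. Thus $U$ is stable under $Z$ and $L_\cO\cap\ft$, and \eqref{eq:approx} follows from \eqref{eq:DL} and \eqref{eq:rescaled}. \qed

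\section{The open image theorem}\label{sec:open}

\subsection{Statement of the result}
Let $A$, $K$, $g$, $d$ and $h$ be as in the introduction, and put $n=2g$. We write $x\ple y$ if $x\le cy^\gamma$ with $c,\gamma>0$ depending only on $g$. Let $T_\ell$ be the Tate module of $A$ and $V_\ell=T_\ell\otimes\Q_\ell$. Let $H\subset\prod_\ell\GL(T_\ell)$ and $H_\ell\subset\GL(T_\ell)$ be the images of the Galois representations $\rho$ and $\rho_\ell$. We view each $\GL(T_\ell)$ as a subgroup of the product.

Let $G_\ell$ be the identity component of the Zariski closure of $H_\ell$. We use the following known facts.
\begin{enumerate}
\item $G_\ell$ is reductive, and the algebra $B_\ell$ that it spans is the commutant of $\End(A_{\bar K})$ in $\End V_\ell$ \cite{Fal}.
\item $H_\ell\cap G_\ell(\Q_\ell)$ is open in $G_\ell(\Q_\ell)$ \cite{Bog}.
\item The rank $r$ of $G_\ell$ and the subgroup $\rho_\ell^{-1}(G_\ell(\Q_\ell))$ do not depend on $\ell$ \cite[no.~133]{SerreIV}.
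\end{enumerate}
An element of $\GL(T_\ell)$ is \emph{residually unipotent} if it is unipotent modulo $\ell$. For a closed subgroup $X$ of $\GL(T_\ell)$ let $X^+$ be the closed subgroup generated by its residually unipotent elements. We use the same notation for subgroups of $\GL(T_\ell/\ell)$, and denote reduction modulo $\ell$ by a bar. Set
\begin{gather*}
\Gamma_\ell=G_\ell(\Q_\ell)\cap\GL(T_\ell),\qquad\Gamma'_\ell=G_\ell^{\der}(\Q_\ell)\cap\GL(T_\ell),\\
S_\ell=(\Gamma'_\ell)^+,\qquad S=\prod_\ell S_\ell .
\end{gather*}

\begin{definition}
A prime $\fq$ of $K$ is \emph{generic} if $A$ has good reduction at $\fq$ and the eigenvalues of $\Frob_\fq$ generate a multiplicative group of rank $r$. Let $Q$ be the least integer such that there are two generic primes of norm at most $Q$ with different residue characteristics.
\end{definition}

Generic primes exist by a theorem of Serre, and also by Proposition \ref{prop:Q} below.

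\begin{theorem}\label{thm:main}
For every abelian variety $A$ over a number field we have
\[
[S:S\cap H]\ple dhQ,\qquad[\Gamma_\ell:\Gamma_\ell\cap H_\ell]\ple dhQ\quad\text{for all primes }\ell .
\]
\end{theorem}

\begin{remark}
One cannot replace $S$ by $\prod_\ell\Gamma_\ell$, since the index of $H$ in that group may be infinite (cf.\ \cite{CM}).
\end{remark}

\begin{corollary}\label{cor:GSp}
If $A$ is principally polarized and $G_\ell=\GSp_{2g}$ for all $\ell$, then $[\GSp_{2g}(\hat\Z):H]\le d\,[S:S\cap H]\ple dhQ$.
\end{corollary}

\begin{proof}
The group $\Sp_{2g}(\Z_\ell)$ is generated by transvections, so $S=\Sp_{2g}(\hat\Z)$. The similitude character of $\rho$ is the cyclotomic character, whose image has index at most $d$ in $\hat\Z^\times$.
\end{proof}

The hypothesis on $G_\ell$ holds if $\End(A_{\bar K})=\Z$ and $g$ lies outside an explicit set of density zero \cite{SerreIV,Pink}.

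\subsection{Reduction to two propositions}
We may replace $K$ by $K(A[15])$. This does not decrease the indices, and it changes $d$ and $Q$ by admissible amounts, as primes above generic primes are generic. The component group of the Zariski closure of $H_\ell$ is then both a $3$-group and a $5$-group. Hence \emph{for the rest of this section $H_\ell\subset G_\ell(\Q_\ell)$ for all $\ell$}, and all endomorphisms of $A_{\bar K}$ are defined over $K$.

Let $\fq_1$ and $\fq_2$ be as in the definition of $Q$. Let $e$ be the least positive integer that kills all roots of unity in number fields of degree at most $n!$. For each $\ell$ choose $\fq_i\nmid\ell$ and put $F_\ell=\rho_\ell(\Frob_{\fq_i})^e$. This element is semisimple, and its eigenvalues generate a free abelian group of rank $r$. So it is generic in $G_\ell$. The number $D(F_\ell)$ is a non-zero rational integer that depends only on $i$, and by Weil's bound its absolute value is at most $(2Q^e)^{n^4}$. Thus there is a positive integer $D$ with
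\begin{equation}\label{eq:D}
D\ple Q,\qquad c_0D(F_\ell)\mid D\quad\text{for all }\ell .
\end{equation}
For $m\ge1$ write $\Gamma'_\ell(m)=\Gamma'_\ell\cap(1+\ell^m\End T_\ell)$.

\begin{proposition}\label{prop:good}
There is a finite set $\Sigma$ of primes with $\prod_{\ell\in\Sigma}\ell\ple dhQ$ such that $S_\ell\subset H$ and $[\Gamma'_\ell:S_\ell]\ple1$ for all $\ell\notin\Sigma$.
\end{proposition}

\begin{proposition}\label{prop:bad}
Let $\Sigma$ be a finite set of primes with product $N$. There are integers $m_\ell\ge1$, $\ell\in\Sigma$, such that $\Gamma'_\ell(m_\ell)\subset H$ and $\prod_{\ell\in\Sigma}\ell^{m_\ell}\ple NdhQ$.
\end{proposition}

These are proved in \S\S\ref{sub:good} and \ref{sub:bad}. We now deduce the theorem from them.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:bad} to the set $\Sigma$ of Proposition \ref{prop:good}. As $H$ is closed and $[\Gamma'_\ell:\Gamma'_\ell(m)]\le\ell^{n^2m}$, we obtain the first inequality, and also
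\begin{equation}\label{eq:derived}
[\Gamma'_\ell:\Gamma'_\ell\cap H_\ell]\ple dhQ\quad\text{for all }\ell .
\end{equation}

It remains to treat the abelian part. Let $\cE$ be the center of $\End(A)\otimes\Q$, an \'etale algebra of degree at most $n$. Let $\nu:G_\ell\to(\Res_{\cE/\Q}\mathbb G_m)_{\Q_\ell}$ be the determinant over $\cE$. The center of $G_\ell$ lies in $(\Res_{\cE/\Q}\mathbb G_m)_{\Q_\ell}$, and $\nu$ ac␊ts on each factor of this torus as a power map of exponent between $1$ and $n$. Hence $G_\ell^\der$ has index at most $n^n$ in $\ker\nu$. In view of \eqref{eq:derived}, it suffices to show that $[\nu(\Gamma_\ell):\nu(H_\ell)]\ple d$.

The character $\nu\circ\rho_\ell$ is attached to an algebraic Hecke character of $K$ with values in $\cE$, whose algebraic part is
\[
\theta:\Res_{K/\Q}\mathbb G_m\to\Res_{\cE/\Q}\mathbb G_m,\qquad\theta(x)=\det{}_{\cE}(x\mid\Lie A)
\]
(see \cite[Ch.~II, III]{SerreAb} and \cite[Ch.~II]{Rib}). Thus $\nu(G_\ell)=\bY_{\Q_\ell}$, where $\bY$ is the image of $\theta$. Moreover, on the units of $\cO_K\otimes\Z_\ell$ the character $\nu\circ\rho_\ell$ agrees with $\theta^{\pm1}$ up to roots of unity of $\cE$. So $\nu(H_\ell)$ contains $\theta(x)^e$ for each such unit $x$.

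We have $\theta=\theta^*\circ N_{K/K^*}$, where the reflex field $K^*\subset K$ embeds in the Galois closure of $\cE$. The matrix of $\theta^*$ on cocharacters has entries between $0$ and $g$. Its columns therefore generate a subgroup of index $\ple1$ in the cocharacter group of $\bY$. Choose a linear section of $\theta^*$ up to this index, and sum its conjugates under the Galois group of the Galois closure of $\cE$. We get a homomorphism $s:\bY\to\Res_{K^*/\Q}\mathbb G_m$ over $\Q$ such that $\theta^*\circ s$ is the $e_1$-th power map, with $e_1\ple1$.

Let $Y$ be the maximal compact subgroup of $\bY(\Q_\ell)$. It contains $\nu(\Gamma_\ell)$, and $s(Y)$ consists of units. Using the inclusion $K^*\subset K$, we see that $\nu(H_\ell)$ contains all $ee_1[K:K^*]$-th powers of elements of $Y$. As a closed subgroup of $(\cO_\cE\otimes\Z_\ell)^\times$, the group $Y$ is topologically generated by $2n$ elements. Hence $[Y:\nu(H_\ell)]\le(ee_1d)^{2n}$.
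\end{proof}

\subsection{Consequences of the isogeny estimates}
We quote the following theorem of Masser and W\"ustholz \cite{MW2,MW3}, in the form given to it by Gaudron and R\'emond \cite{GR}.

\begin{theorem}\label{thm:isog}
Let $A_1$ be an abelian variety over a number field $K_1$, and put $b=[K_1:\Q]\max(1,h_{\mathrm{Fal}}(A_1))$. There are $c$ and $\gamma$, depending only on $\dim A_1$, with the following properties.
\begin{enumerate}
\item If $A_2$ is isogenous to $A_1$ over $K_1$, there are $K_1$-isogenies in both directions of degree at most $cb^\gamma$.
\item The discriminant of $\End_{K_1}(A_1)$ with respect to the trace form on the first homology is at most $cb^\gamma$ in absolute value.
\end{enumerate}
\end{theorem}

For a finite extension $K'$ of $K$ let $R_\ell(K')$ be the $\Z_\ell$-span of $\rho_\ell(\Gal_{K'})$. It is an order of $B_\ell$, because $G_\ell$ is connected.

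We record a property of orders $R\subset\End T_\ell$ in semisimple algebras for which the trace form is unimodular. Such an $R$ is equal to $(R\otimes\Q)\cap\End T_\ell$. The radical of $R/\ell R$ lies in the kernel of the trace form, so $R/\ell R$ is semisimple. Consequently $R$ is a product of matrix algebras over unramified extensions of $\Z_\ell$.

The next lemma is a variant of the refinements of the Tate conjecture in \cite{MW4}.

\begin{lemma}\label{lem:disc}
We have $\prod_\ell\ell^{\delta(R_\ell(K'))}\ple[K':\Q]\,h$.
\end{lemma}

\begin{proof}
Write $R_\ell=R_\ell(K')$ and choose maximal orders $O_\ell\supset R_\ell$ of $B_\ell$. Let $\Sigma$ be a finite set of primes. Identify $\End V_\ell$, on which the Galois group acts by left multiplication, with $V_\ell(A^n)$. For $\ell\in\Sigma$ consider the Galois stable lattices
\[
\Lambda_\ell=R_\ell+\ell^k\End T_\ell,\qquad\Lambda'_\ell=O_\ell\cdot\End T_\ell,
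\]
where $k$ is so large that $\Lambda_\ell\cap B_\ell=R_\ell$. They are the Tate modules at $\Sigma$ of two abelian varieties that are isogenous to $A^n$ over $K'$. Applying Theorem \ref{thm:isog} twice to $A^n$, we get an isogeny $u$ from the second to the first of degree $a\ple[K':\Q]h$. Then $a\Lambda_\ell\subset u\Lambda'_\ell\subset\Lambda_\ell$. The map $u$ commutes with the Galois action, and hence with $B_\ell$. So $u\Lambda'_\ell$ is stable under $O_\ell$. It contains $a\cdot1$, and therefore $aO_\ell\subset\Lambda_\ell\cap B_\ell=R_\ell$. Thus $\prod_{\ell\in\Sigma}[O_\ell:R_\ell]\le a^{n^2}$, and the bound is independent of $\Sigma$.

By the standard bounds for the differents of local fields and division algebras, $\delta(O_\ell)$ is bounded in terms of $n$. Suppose that $\ell>n$ and that $\ell$ does not divide the discriminant of $\End(A)$. Then $\End(A)\otimes\Q_\ell$ is a product of matrix algebras over unramified fields, and so is its commutant $B_\ell$. On each simple factor of $B_\ell$ the trace is a multiple of the reduced trace over $\Q_\ell$ by a positive integer $\le n$. Hence $\delta(O_\ell)=0$. The lemma now follows from \eqref{eq:disc} and the second part of Theorem \ref{thm:isog}.
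\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}\label{sub:good}
We denote by $\ell_0$ a sufficiently large constant depending only on $n$. The following consequence of Nori's theorem goes back to Serre \cite[no.~137]{SerreIV}.

\begin{lemma}\label{lem:nori}
Let $\ell>\ell_0$, and let $Y\subset\GL_n(\F_\ell)$ be a subgroup such that $Y^+$ acts semisimply. Then $Y^+$ is a central quotient of the group of $\F_\ell$-points of a simply connected semisimple group. In particular it is perfect. Moreover, there is an abelian subgroup $W\subset Y$ centralizing $Y^+$ such that $[Y:Y^+W]\le J$, where $J$ depends only on $n$.
\end{lemma}

\begin{proof}
By \cite[Theorem B]{Nori} we have $Y^+=\bS(\F_\ell)^+$, where $\bS$ is the algebraic group generated by the one-parameter subgroups $\exp(t\log u)$, for $u\in Y$ of order $\ell$. Since $Y^+$ acts semisimply, it has no non-trivial normal $\ell$-subgroup. Hence $\bS$ is reductive, and therefore semisimple. The group $\bS(\F_\ell)^+$ is the image of the rational points of the simply connected cover, and its image in $\Aut(\bS)(\F_\ell)$ has bounded index. As $Y$ normalizes $\bS$, it follows that $Y^+W_0$ has bounded index in $Y$, where $W_0$ is the centralizer of $\bS$ in $Y$. An element of order $\ell$ in $W_0$ would be central in $\bS$, which is impossible. So $W_0$ has order prime to $\ell$, and Jordan's theorem provides $W$.
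\end{proof}

We also need the following result, which is \cite[Theorem 4.3 and Proposition 4.7]{FL} applied to $\SL_{n+1}\supset\GL_n$.

\begin{theorem}[Finis--Lapid]\label{thm:FL}
Let $\ell>\ell_0$ and let $X$ be a closed subgroup of $\GL_n(\Z_\ell)$. The $\Z_\ell$-span $L(X)$ of the logarithms of its residually unipotent elements is a Lie algebra of integral matrices. Its reduction is spanned by the logarithms of the elements of order $\ell$ of $\bar X$. Every residually unipotent $x\in\GL_n(\Z_\ell)$ with $\log x\in L(X)$ belongs to $X$.
\end{theorem}

\emph{The set $\Sigma$.} Let $\Sigma_1$ be the set of primes with $\ell\le\ell_0$, or $\ell\mid D$, or $\delta(R_\ell(K))>0$. By \eqref{eq:D} and Lemma \ref{lem:disc}, their product is $\ple dhQ$. For $\ell\notin\Sigma_1$ the algebra $R_\ell(K)/\ell$ is semisimple. So $\bar H_\ell$ acts semisimply, and by Clifford's theorem so does $\bar H_\ell^+$. Let $\bar H_\ell^+W_\ell$ be the subgroup given by Lemma \ref{lem:nori}, and let $K_\ell$ be the corresponding extension of $K$, of degree at most $J$. Set
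\[
\Sigma_2=\{\ell\notin\Sigma_1:\delta(R_\ell(K_\ell))>0\}.
\]
Take any $k$ primes of $\Sigma_2$, with product $N$, and apply Lemma \ref{lem:disc} to the compositum of their fields $K_\ell$. We get $N\le c(J^kdh)^\gamma$. We may assume that $\ell_0\ge J^{2\gamma}$, so that $J^{k\gamma}\le N^{1/2}$ and $N\ple dh$. Therefore $\Sigma=\Sigma_1\cup\Sigma_2$ is finite and has the required size. From now on fix $\ell\notin\Sigma$.

\smallskip
\emph{The $\ell$-adic image.} We use the notation of \S\ref{sec:approx} for $G=G_\ell$ and $T=T_\ell$. The algebra $L=L(H_\ell)$ is a Lie lattice normalized by $F_\ell$. Let $R=R_\ell(K_\ell)$. Since $\delta(R)=0$, we have $R=B_\ell\cap\End T_\ell$, and its center $Z$ surjects onto the center of $R/\ell R$. The algebra $R/\ell R$ is spanned by $\bar H_\ell^+W_\ell$. Here $W_\ell$ is central, and each element of order $\ell$ in $\bar H_\ell$ is a polynomial in its logarithm, which lies in $\bar L$. By Nakayama's lemma, $L$ and $Z$ generate $R$. Corollary \ref{cor:disc} now shows that $L$ has level $1$, that is,
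\begin{equation}\label{eq:level1}
L_0=[L_0,L_0]\subset L .
\end{equation}
The logarithms of the residually unipotent elements of $\Gamma'_\ell$ lie in $L_0$. Hence $S_\ell\subset H_\ell$ by Theorem \ref{thm:FL}. Conversely, $\bar H_\ell^+$ is perfect and $[H_\ell,H_\ell]\subset\Gamma'_\ell$, so that $\bar H_\ell^+\subset\bar\Gamma'_\ell$. Thus
\begin{equation}\label{eq:Sbar}
\bar S_\ell=(\bar\Gamma'_\ell)^+=\bar H_\ell^+ .
\end{equation}

Next we bound $[\Gamma'_\ell:S_\ell]$. Apply Lemma \ref{lem:nori} to $Y=\bar\Gamma'_\ell$. If $x\in\Gamma'_\ell$ reduces into $W$, it acts trivially on $\bar L$, and hence on $L_0/\ell L_0$. Write $x=x_1x_2$, where $x_1$ has finite order prime to $\ell$, $x_2$ is residually unipotent, and both are limits of powers of $x$. Then $x_2\in S_\ell$. The element $x_1$ acts trivially on $L_0$, so it is central in $G_\ell^\der$. The order of this center is bounded in terms of $n$, and therefore $[\Gamma'_\ell:S_\ell]\ple1$.

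\smallskip
\emph{Independence from the other primes.} The group $S_\ell$ is topologically perfect. Indeed, consider a continuous homomorphism from $S_\ell$ to a group of prime order. Its restriction to the uniform group $\Gamma'_\ell(1)=\exp\ell L_0$ is either trivial or given by a linear form on $L_0/\ell L_0$ that is invariant under $\bar H_\ell^+$. Taking logarithms, we see that such a form vanishes on $[\bar L,L_0/\ell L_0]$. It is therefore zero by \eqref{eq:level1}. The homomorphism thus factors through the perfect group \eqref{eq:Sbar}, and is trivial.

Suppose that $S_\ell\not\subset H$. The group $H\cap\GL(T_\ell)$ is normal in $H_\ell$, so $S_\ell/(S_\ell\cap H)$ has a finite simple quotient $\Pi$. By the above, $\Pi$ is a non-abelian quotient of $\bar H_\ell^+$, and so it is of Lie type in characteristic $\ell$. In particular it contains a non-trivial image of $\SL_2(\F_\ell)$. Hence it has an element $u$ of order $\ell$ that is conjugate to $u^{a^2}$ for all $a\in\F_\ell^\times$.

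On the other hand, by Goursat's lemma $\Pi$ is a quotient of a closed subgroup $X$ of $\prod_{p\ne\ell}\GL(T_p)$. Let $P$ be a Sylow pro-$\ell$ subgroup of $X$. Its projections are finite $\ell$-groups, and they are diagonalizable over $\bar\Q_p$ because $\ell>n$. Hence $P$ is abelian, and $t^{n!}$ centralizes $P$ whenever $t$ normalizes it. By the Frattini argument, the Sylow $\ell$-subgroups of $\Pi$ have the same two properties. Burnside's fusion lemma then gives $a^{2\cdot n!}=1$ for all $a\in\F_\ell^\times$. This is false for $\ell>\ell_0$, and the proposition is proved. \qed

\subsection{Proof of Proposition \ref{prop:bad}}\label{sub:bad}
For $\ell\in\Sigma$ put $\ell'=\ell$ if $\ell$ is odd and $\ell'=4$ if $\ell=2$. The group $H_\ell\cap(1+\ell'\End T_\ell)$ is a torsion-free pro-$\ell$ group of rank at most $n^2$. By \cite[Theorems 3.10 and 4.5]{DDMS} it has a uniform characteristic open subgroup $U_\ell$ of index $\ple\ell$. Then $\log U_\ell$ is a powerful Lie algebra \cite[Proposition 2.7]{FL}. Therefore
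\[
L_\ell=\ell'^{-1}\log U_\ell
\]
is a Lie lattice normalized by $F_\ell$. Since $\ell'^j/j!\in\Z_\ell$, the algebra generated by $L_\ell$ contains $U_\ell$.

Let $K'$ be the fixed field of $\bigcap_{\ell\in\Sigma}\rho_\ell^{-1}(U_\ell)$. We have $[H_\ell:U_\ell]\le\ell^C$ with $C$ depending only on $n$, so $[K':K]\ple N$. The algebra generated by $L_\ell$ contains $R_\ell(K')$. Let $\ell^{k_\ell}$ be the level of $L_\ell$. Corollary \ref{cor:disc}, Lemma \ref{lem:disc} and \eqref{eq:D} give
\begin{equation}\label{eq:k}
\prod_{\ell\in\Sigma}\ell^{k_\ell}\ple NdhQ .
\end{equation}

Fix $\ell\in\Sigma$ and write $k=k_\ell$. Recall that $\Gamma'_\ell(m)=\exp\ell^mL_0$ for $m\ge2$ \cite[Proposition 2.7]{FL}. As $\ell^kL_0\subset L_\ell$, we have $\Gamma'_\ell(k+2)\subset H_\ell$. This is a normal pro-$\ell$ subgroup, so it lies in the projection of a Sylow pro-$\ell$ subgroup $P$ of $H$. The projections of $P$ at the primes $p\ne\ell$ are finite subgroups of $\GL_n(\Q_p)$. By Jordan's theorem there is $e_2\ge1$, depending only on $n$, such that $x^{e_2}$ and $y^{e_2}$ commute in all these projections, for any $x,y\in P$.

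Put $j=k+2+v(e_2)$. Every element of $\Gamma'_\ell(j)$ is an $e_2$-th power in $\Gamma'_\ell(k+2)$. Therefore $H$ contains all commutators of elements of $\Gamma'_\ell(j)$. For $a,b\in L_0$ and $i\ge j$ we have
\[
[\exp\ell^ja,\exp\ell^ib]\equiv1+\ell^{i+j}[a,b]\pmod{\ell^{i+2j-1}},
\]
and $i+2j-1\ge i+j+k+1$. Now $\ell^kL_0\subset[L_0,L_0]$. It follows that for each $m\ge2j+k$ and each $x\in L_0$ there is an element of $H\cap\Gamma'_\ell$ congruent to $1+\ell^mx$ modulo $\ell^{m+1}$. These elements represent all of $\Gamma'_\ell(m)/\Gamma'_\ell(m+1)$. Since $H$ is closed, it contains $\Gamma'_\ell(m_\ell)$ with
\[
m_\ell=2j+k=3k_\ell+4+2v(e_2).
\]
The proposition follows from \eqref{eq:k}. \qed

\section{Bounds in terms of the height}\label{sec:height}

\subsection{Statement of the result}
Let $A$ and $K$ be arbitrary again. Let $I(A/K)$ be the largest of the indices in Theorem \ref{thm:main}. Let $\Delta$ be the product of the rational primes that ramify in $K$ or lie below a prime of bad reduction of $A$. In this section $c$ denotes constants depending only on $g$ and $d$, while $\gamma$ depends only on $g$. By GRH we mean the Riemann hypothesis for Dedekind zeta functions.

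\begin{theorem}\label{thm:height}
We have $I(A/K)\le(2\Delta)^{c}h^\gamma$ and $I(A/K)\le e^{ch}$. Under GRH we have $I(A/K)\le ch^\gamma$. In the situation of Corollary \ref{cor:GSp}, the same bounds hold for $[\GSp_{2g}(\hat\Z):H]$.
\end{theorem}

\begin{remark}
The auxiliary primes serve to exclude congruences with subgroups of smaller rank, such as $\SL_2\otimes\SO_g\subset\Sp_{2g}$. These act irreducibly and so are not detected by the isogeny estimates. The only use of GRH is in finding such primes.
\end{remark}

\subsection{The auxiliary primes}
The next proposition combines Serre's theory of Frobenius tori \cite[no.~133]{SerreIV} with Faltings' use of Nakayama's lemma in \cite{Fal}. Under GRH, a bound for the auxiliary prime is also given in \cite{Zyw}.

\begin{proposition}\label{prop:Q}
We have $Q\le(2\Delta)^c$, and $Q\le c(\log2\Delta)^2$ under GRH.
\end{proposition}

\begin{proof}
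A prime below a generic prime is generic, provided that it has good reduction, and the primes we construct will not divide $15\Delta$. So we may replace $K$ by $K(A[15])$, which is unramified outside $15\Delta$. Then $H_3\subset G_3(\Q_3)$.

Let $\lambda_1,\dots,\lambda_n$ be the Frobenius eigenvalues at a prime $\fq$ of good reduction. For $m\in\Z^n$, Kronecker's theorem shows that $\lambda^m=\prod\lambda_i^{m_i}$ is a root of unity if and only if $\sum m_i=0$ and $\sum m_iw(\lambda_i)=0$ for all valuations $w$ above the residue characteristic. The slopes $w(\lambda_i)/w(\mathrm N\fq)$ are rational numbers in $[0,1]$ with denominator at most $n$. So only finitely many systems of linear equations occur. The roots of unity in question have bounded order. Hence there is $b$, depending only on $g$, such that the relations $\lambda^m=1$ with $m\in\Omega=\{-b,\dots,b\}^n$ generate a subgroup of finite index in the group of all relations.

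Define class functions $\phi_j$ on $\GL_n$ by
\[
\prod_{m\in\Omega}(t+1-\lambda(x)^m)=\sum_j\phi_j(x)t^j,
\]
where $\lambda(x)$ is the tuple of eigenvalues of $x$. Let $\chi$ be the tuple of weights of a maximal torus of $G_3$, and let $k$ be the number of $m\in\Omega$ with $\chi^m=1$. The function $\phi_k$ is not identically zero on $G_3$, and hence not on $H_3$. Suppose that $\fq\nmid3$ is a prime of good reduction and that $\phi_k(\rho_3(\Frob_\fq))\ne0$. The semisimple element $\rho_3(\Frob_\fq)$ lies in a maximal torus, and every relation in $\Omega$ that it satisfies holds on this torus. Therefore $\fq$ is generic.

The functions $\phi_j$ are matrix coefficients of a representation $\tau$ of $\GL_n$ over $\Q$ that depends only on $g$. Let $M$ be the $\Z_3$-algebra spanned by $\tau(H_3)$. A suitable non-zero multiple of $\phi_k$ extends to a surjective linear form $\psi:M\to\Z_3$. The homomorphism $\Gal_K\to(M/3M)^\times$ cuts out an extension $K_1/K$ of bounded degree, unramified outside $15\Delta$. The reduction of $\psi$ is a non-zero class function on $\Gal(K_1/K)$. Thus there is a conjugacy class $\sigma$ such that each prime $\fq\nmid15\Delta$ with Frobenius class $\sigma$ is generic.

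Let $a$ be the product of the primes dividing $15\Delta$, and let $p$ be the least prime exceeding $[K:\Q]$. Put $K_2=K_1(\mu_p,a^{1/p})$. Every prime of $K$ dividing $a$ ramifies in $K_2$. The degree of $K_2$ is at most $c$, and $K_2$ is unramified over $\Q$ outside $ap$. Hence $\log|\disc K_2|\le c\log2\Delta$. By \cite[Theorem 1.1]{LMO}, there is a prime $\fq_1$ of $K$, unramified in $K_2$, whose Frobenius class lies above $\sigma$ and whose norm is at most $2|\disc K_2|^C$, with $C$ absolute. Under GRH the norm can be taken to be at most $C(\log|\disc K_2|)^2$ \cite[Th\'eor\`eme 5]{SerreCheb}. The prime $\fq_1$ does not divide $a$, so it is generic. To obtain $\fq_2$, repeat the argument with $a$ multiplied by the residue characteristic of $\fq_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:height}}
Theorem \ref{thm:main} and Proposition \ref{prop:Q} give the first inequality, and under GRH they give $I(A/K)\le c(h\log2\Delta)^\gamma$. It therefore suffices to reduce to the case where
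\begin{equation}\label{eq:Delta}
\log2\Delta\le ch .
\end{equation}

First we may replace $A$ by $(A\times A^\vee)^4$, which is principally polarized \cite{Zar} and has $8$ times the Faltings height of $A$. Indeed, a polarization of $A$ identifies the Tate module of $A^\vee$ with the lattice dual to $T_\ell$ in $V_\ell$. This lattice is stable under $\Gamma_\ell$, which consists of symplectic similitudes with unit multiplier. So the groups $\Gamma_\ell$, $S$ and $H$ are unchanged.

Let $\mathcal M$ be the fine moduli scheme over $\Q$ of principally polarized abelian varieties with full level $15$ structure. Fix a projective embedding of its Satake compactification by modular forms. Over $K_0=K(A[15])$, the variety $A$ defines a point $x$ of $\mathcal M$. Let $K_1=\Q(x)\subset K_0$, and let $A_1/K_1$ be the fiber at $x$ of the universal family. Then $A_1$ and $A$ become isomorphic over $K_0$, so that
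\[
I(A/K)\le I(A/K_0)\le[K_0:K_1]\,I(A_1/K_1).
\]
By Faltings' comparison of heights, the logarithmic Weil height of $x$ is at most $ch$ (\cite{Fal}, \cite[Ch.~V, \S4]{FC}). By \cite[Theorem 2]{Sil} it follows that $\log|\disc K_1|\le ch$.

Finally, $\mathcal M$ and the universal family extend over $\Z[1/m_0]$ for some fixed $m_0$. The boundary is cut out by finitely many fixed forms, and one of them does not vanish at $x$. At a prime of bad reduction of $A_1$ not dividing $m_0$, the point $x$ reduces into the boundary, and so this form vanishes on the reduction of $x$. By the product formula, the logarithms of the norms of these primes have sum at most $ch$. Hence \eqref{eq:Delta} holds for $A_1/K_1$. The last assertion follows from Corollary \ref{cor:GSp}. \qed

\begin{thebibliography}{99}
\small
\bibitem{Bog} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris \textbf{290} (1980).
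\bibitem{CM} A. Cadoret and B. Moonen, \emph{Integral and adelic aspects of the Mumford--Tate conjecture}, arXiv:1508.06426.
\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).
\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{FL} T. Finis and E. Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. \textbf{20} (2018).
\bibitem{Fur} L. Furio, \emph{Effective bounds for adelic Galois representations attached to elliptic curves over the rationals}, preprint, 2024.
\bibitem{GG} Z. Gao and K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.
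\bibitem{GR} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. \textbf{163} (2014).
\bibitem{LMO} J. Lagarias, H. Montgomery and A. Odlyzko, \emph{A bound for the least prime ideal in the Chebotarev density theorem}, Invent. Math. \textbf{54} (1979).
\bibitem{Lom1} D. Lombardo, \emph{Bounds for Serre's open image theorem for elliptic curves over number fields}, Algebra Number Theory \textbf{9} (2015).
\bibitem{Lom2} D. Lombardo, \emph{An explicit open image theorem for products of elliptic curves}, J. Number Theory \textbf{168} (2016).
\bibitem{Lom3} D. Lombardo, \emph{Explicit surjectivity of Galois representations for abelian surfaces and $\GL_2$-varieties}, J. Algebra \textbf{460} (2016).
\bibitem{Lom4} D. Lombardo, \emph{Galois representations attached to abelian varieties of CM type}, Bull. Soc. Math. France \textbf{145} (2017).
\bibitem{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.
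\bibitem{MW1} D. Masser and G. W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. \textbf{25} (1993).
\bibitem{MW2} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. \textbf{215} (1994).
\bibitem{MW3} D. Masser and G. W\"ustholz, \emph{Factorization estimates for abelian varieties}, Publ. Math. IH\'ES \textbf{81} (1995).
\bibitem{MW4} D. Masser and G. W\"ustholz, \emph{Refinements of the Tate conjecture for abelian varieties}, in: Abelian varieties (Egloffstein, 1993), de Gruyter, 1995.
\bibitem{Nori} M. Nori, \emph{On subgroups of $\GL_n(\F_p)$}, Invent. Math. \textbf{88} (1987).
\bibitem{Pink} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998).
\bibitem{Rib} K. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. \textbf{98} (1976).
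\bibitem{SerreAb} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.
\bibitem{SerreCheb} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981).
\bibitem{SerreIV} J.-P. Serre, \emph{\OE uvres IV}, Springer, 2000, nos.~133--138.
\bibitem{Sil} J. Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984).
\bibitem{Ste} R. Steinberg, \emph{Lectures on Chevalley groups}, Amer. Math. Soc., 2016.
\bibitem{Win} J.-P. Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. Reine Angew. Math. \textbf{553} (2002).
\bibitem{Zar} Yu. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. \textbf{79} (1985).
\bibitem{Zyw} D. Zywina, \emph{An effective open image theorem for abelian varieties}, preprint, 2019.
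\end{thebibliography}

\end{document}
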